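# The entangling capacity of a quantum gate is uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The entangling capacity of a unitary gate on $\mathbb C^n\otimes\mathbb C^n$ is the supremum of the increase in entanglement produced by one use of the gate, when both parties may attach ancillas of any finite dimension. It is also the optimal asymptotic rate at which the gate generates entanglement. Bennett, Harrow, Leung and Smolin asked how large the ancillas must be. We show that no computable function of $n$ is large enough.

We first construct explicit gates on $O(\log r)$ qubits that need $\Omega(r)$ ancilla qubits to reach their capacity. They come from extreme points of the elliptope, through the Clifford rigidity that Prakash, Sikora, Varvitsiotis and Wei used for the completely positive semidefinite rank. The same construction with complex coefficients encodes nonlocal games. Using $\mathrm{MIP}^*=\mathrm{RE}$, we deduce that for every $k\ge5$ no algorithm distinguishes gates of entangling capacity at most $8$ from gates that swap $k$ qubits exactly with the help of a catalyst. Hence the entangling, classical and quantum capacities of a gate cannot be approximated within any additive constant or any constant factor.

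Lastly, we show that the entangling capacity of a bipartite Hamiltonian is uncomputable.

## 1. Introduction

### 1.1. Setting the scene

Suppose that Alice and Bob interact through a unitary $U$ on $\mathbb C^n\otimes\mathbb C^n$. We call $U$ a *gate* of *local dimension* $n$. For a bipartite unit vector $\psi$, let $S(\psi)$ be the entropy of Alice's reduced state, in bits.

**Definition 1.1.** For $d\ge1$ set
$$E_d(U):=\max_\psi\ \big[S\big((U\otimes \mathrm{id})\psi\big)-S(\psi)\big],$$
where $\psi$ ranges over pure states in which each party also holds an ancilla of dimension $d$. The *entangling capacity* of $U$ is $E(U):=\sup_d E_d(U)$.

The study of this quantity goes back to [7, 12, 2, 14]. Ancillas can certainly help: the swap of two $k$-qubit registers has $E_1=0$ and $E=2k$. It is also known that $E(U)$ and $E(U^\dagger)$ can differ [16], even by a large amount [10].

Each $E_d(U)$ can be computed to any precision, by maximizing over a fine net of a sphere. The difficulty lies in the supremum over $d$, and the ancilla size was raised as an open problem in [2].

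> *Question:* How large must $d$ be, in terms of $n$, for $E_d(U)$ to reach or approximate $E(U)$? In particular, can $E(U)$ be computed?

We know of no earlier superpolynomial lower bound on $d$, and of no undecidability result for $E(U)$. The nearest results concern other quantities. Ahmed and Smith [1] showed that the squashed entanglement need not be attained in finite dimension. Capacities of channels with memory are uncomputable [8], and nonlocal games have been encoded into multiple access channels [13]. Bhattacharyya, Mehta and Zhao [4] used $\mathrm{MIP}^*=\mathrm{RE}$ to show that a restricted one-shot zero-error capacity is uncomputable.

### 1.2. Physical motivation

Although Definition 1.1 involves a single use of the gate, it describes an asymptotic task.

**Theorem 1.2** ([2, 14]). *The optimal number of ebits generated per use of $U$, when local operations and classical communication are free, equals $E(U)$.*

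A gate can also carry messages. Let $C(U)$ and $Q(U)$ be the optimal numbers of bits and of qubits that Alice can send to Bob per use of $U$, with vanishing error. Here local operations are free, but there is no other communication and no prior entanglement. The following notion lets us treat all three capacities together. We call a bipartite vector *flat* if its nonzero Schmidt coefficients are equal.

**Definition 1.3.** A gate *swaps $k$ qubits catalytically* if each party's input contains a $k$-qubit register with the following property. When the other registers and some finite ancillas are in a suitable flat state $\omega$, the gate exchanges the two $k$-qubit registers and changes $\omega$ only by fixed local unitaries.

**Proposition 1.4.** *For any gate $U$ we have that:*

*(i) $Q(U)\le C(U)\le E(U)$;*

*(ii) if $U$ swaps $k\ge1$ qubits catalytically, then $E(U)\ge2k$ and $Q(U)\ge k$.*

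*Proof.* Part (i) is from [2], and we recall the argument for its second inequality. Purify a protocol with $t$ uses, and let Alice keep a coherent copy of a uniformly random message. The final entanglement is at most $tE(U)$. It equals the entropy of Bob's average state, which bounds his information by Holevo's theorem.

For (ii), entangle each $k$-qubit register maximally with a local ancilla. One use then gains $2k$ ebits. In particular $U$ is not a product of local unitaries, so it entangles some product state with ancillas. By entanglement concentration, which needs no communication, finitely many uses produce $\omega$ to any accuracy. Every later use sends $k$ qubits and restores $\omega$. These steps are exact, so the initial error does not grow. ∎

### 1.3. Contributions and paper organization

We start from an idea of Prakash, Sikora, Varvitsiotis and Wei [18], which builds on work of Tsirelson [22]. Take unit vectors whose Gram matrix is an extreme point of the elliptope. Observables that satisfy the same linear relations as these vectors must represent a Clifford algebra, so they have exponential size. In [18] this yields matrices of large completely positive semidefinite rank. We build a gate that has large capacity only when the ancillas carry unitaries satisfying prescribed linear relations.

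Section 2 fixes notation. In Section 3 we bound $E_d(U)$ by a Schatten $4$-norm, and we extend partial isometries to gates while controlling this norm. In Section 4 we attach a gate to any system of linear relations. In Section 5 we apply this to the elliptope and obtain our first result (cf. Theorem 5.2). A matrix is called *rational* if its entries lie in $\mathbb Q(i)$.

**Result 1.** *For every even $r\ge2$ there is an explicit rational gate of local dimension $r^{O(1)}$ whose entangling capacity cannot be attained with ancillas of dimension less than $2^{r/2-O(\log r)}$.*

With complex coefficients, linear relations among unitaries can express projective measurements. In Section 6 we combine this with $\mathrm{MIP}^*=\mathrm{RE}$ [11, 5] to answer the Question (cf. Theorem 6.2 and Corollary 6.3).

**Result 2.** *Given a Turing machine $\mathcal M$ and an integer $k\ge1$, one can compute a rational gate $U$ such that:*

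- *if $\mathcal M$ halts, then $U$ swaps $k$ qubits catalytically;*
- *if $\mathcal M$ does not halt, then $E(U)\le8$.*

*Consequently, none of $E,C,Q$ can be approximated within any additive constant or any constant factor, and the ancillas admit no computable dimension bound.*

Finally, in Section 7 we turn to continuous time (cf. Theorem 7.1).

**Result 3.** *The entangling capacity of a rational bipartite Hamiltonian cannot be approximated within any additive constant.*

We do not decide whether a single gate can fail to attain its capacity in every finite dimension. Our results also do not cover the entanglement-assisted classical capacity.

## 2. Preliminaries

**Linear algebra.** We write $M_n$ for the complex $n\times n$ matrices and $e_{jl}$ for the matrix units. We set $\langle X,Y\rangle=\mathrm{Tr}(X^*Y)$ and denote the Schatten norms by $\|\cdot\|_p$. On $M_d$ we put $\tau=\mathrm{Tr}/d$ and $\|X\|_\tau^2=\tau(X^*X)$. The symbol $\log$ refers to base $2$.

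Let $A,B$ be positive semidefinite (psd), and let $1_{>t}(A)$ be the spectral projector of $A$ for $(t,\infty)$. Then
$$\|A-B\|_4^2\le\|A^2-B^2\|_2, \tag{1}$$
$$\int_0^\infty\|1_{>t}(A^2)-1_{>t}(B^2)\|_2^2\,dt\le\|A-B\|_2\,\|A+B\|_2. \tag{2}$$
For (1) see [3, Theorem X.1.3]. Inequality (2) is due to Connes [6]. In terms of eigenvalues $a_j,b_l$ and eigenvectors $x_j,y_l$, its left side is $\sum_{j,l}|a_j^2-b_l^2|\,|\langle x_j,y_l\rangle|^2$, so it follows from Cauchy–Schwarz.

**Bipartite operators.** We identify $\mathbb C^n\otimes\mathbb C^n$ with $M_n$, rows belonging to Alice and columns to Bob. Schmidt coefficients become singular values, and local unitaries act by $\psi\mapsto A\psi B$. A gate is a linear map on $M_n$ that preserves $\|\cdot\|_2$. The swap of $k$ qubits is the transposition $\Theta_k$ on $M_{2^k}$. States with ancillas lie in $M_n\otimes M_d$. We reorder such tensor factors freely, and often write $T$ for $T\otimes\mathrm{id}$.

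For a linear map $T$ on $M_n$, let $T^\dagger$ be its adjoint. We call $T$ a *partial isometry* if $T^\dagger T$ is a projector. Define
$$\|T\|_{p,d}:=\max_{0\ne\psi\in M_n\otimes M_d}\frac{\|T\psi\|_p}{\|\psi\|_p},\qquad \|T\|_{p,\mathrm{cb}}:=\sup_d\|T\|_{p,d}.$$
By duality, $\|T^\dagger\|_{p,d}=\|T\|_{p',d}$ when $1/p+1/p'=1$. By the Riesz–Thorin theorem for Schatten classes, $\log\|T\|_{p,d}$ is a convex function of $1/p$.

**Nonlocal games.** A *game* has a finite set of questions, the answer set $[m]=\{1,\dots,m\}$, a distribution $\mu$ on pairs of questions, and a set $\Lambda$ of losing pairs $((s,a),(t,b))$ with $\mu(s,t)>0$. A *synchronous strategy* consists of projectors $P_{(s,a)}\in M_d$ with $\sum_aP_{(s,a)}=I$ for each $s$. Its *loss* is $\sum_\Lambda\mu(s,t)\,\tau(P_{(s,a)}P_{(t,b)})$. We use $\mathrm{MIP}^*=\mathrm{RE}$ in the following form.

**Theorem 2.1** ([11]; [5, Theorem 1.1]). *From a Turing machine $\mathcal M$ one can compute a game with the following properties. If $\mathcal M$ halts, some synchronous strategy has loss $0$. Otherwise, every synchronous strategy has loss at least $1/2$.*

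## 3. Studying the entangling capacity

### 3.1. An upper bound

Our first step replaces entropies by a norm. This makes the triangle inequality available.

**Lemma 3.1.** *For any gate $U$ and any $d\ge1$ we have $E_d(U)\le4\log\|U^\dagger\|_{4,d}$.*

*Proof.* Let $\psi$ be a unit vector and $\varphi=U\psi$. For $\theta\in[0,1]$ put $1/p=1/2-\theta/4$. Since $\|U^\dagger\|_{2,d}=1$, interpolation gives
$$\log\|\psi\|_p\le\theta\log\|U^\dagger\|_{4,d}+\log\|\varphi\|_p.$$
Both sides vanish at $\theta=0$. At that point $\log\|\psi\|_p$ has derivative $-S(\psi)/4$ with respect to $\theta$, and likewise for $\varphi$. Comparing derivatives proves the claim. ∎

### 3.2. Basic norm estimates

**Lemma 3.2.** *Let $T$ and $T'$ be linear maps on $M_n$ and $M_{n'}$, and let $1\le p\le\infty$.*

*(i) Any average of maps $\psi\mapsto A\psi B$ with $\|A\|_\infty,\|B\|_\infty\le1$ has $\|\cdot\|_{p,\mathrm{cb}}\le1$.*

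*(ii) We have $\|T\otimes T'\|_{p,d}\le\|T\|_{p,n'd}\,\|T'\|_{p,\mathrm{cb}}$.*

*(iii) If $\|T\|_{2,1}\le1$, then $\|T\|_{p,\mathrm{cb}}\le n^4$.*

*(iv) We have $\|\Theta_k\|_{4,\mathrm{cb}}\le2^{k/2}$.*

*Proof.* Part (i) follows from Hölder's inequality. For (ii), apply the two maps in turn. For (iii), expand $T$ in the $n^4$ maps $\psi\mapsto e_{ab}\psi e_{cf}$; all coefficients have modulus at most $1$. For (iv), note that $\psi^{\mathsf T}=2^{-k}\sum_P\pm P\psi P$, summed over the $4^k$ Pauli strings. Hence $\|\Theta_k\|_{\infty,\mathrm{cb}}\le2^k$, and we interpolate with $p=2$. ∎

By (i), deleting the off-diagonal blocks of a matrix does not increase any Schatten norm.

### 3.3. Going from partial isometries to gates

The usual unitary dilation of a partial isometry $T$ involves $T^\dagger$, whose $4$-norm may be much larger than that of $T$. To suppress the unwanted entries, we let them create many ebits, which are then removed two at a time along a cycle. A cycle with one large step and many small ones also underlies the asymmetric gate of Harrow and Shor [10].

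**Theorem 3.3.** *Given a rational partial isometry $T$ on $M_n$, one can compute an integer $b=n^{O(1)}$, a flat unit vector $\beta\in M_b$ and a rational gate $U$ on $M_n\otimes M_b$ such that:*

*(i) $U(T\psi\otimes\beta)=\psi\otimes\beta$ whenever $T^\dagger T\psi=\psi$;*

*(ii) $E_d(U)\le4\log\big(\|T\|_{4,d}+15/4\big)$ for all $d$.*

*Proof.* Let $L$ be the least integer with $2^L\ge144n^8$. Take diagonal projectors $Q,Q_0,\dots,Q_{2L}$ that sum to $I_b$, where $Q$ has rank $4^L$ and $Q_j$ has rank $4^j$. Thus $b=O(16^L)$. The vectors
$$\beta:=2^{-L}Q,\qquad\beta_j:=2^{-j}Q_j$$
are orthonormal, with $\|\beta\|_4=2^{-L/2}$ and $\|\beta_j\|_4=2^{-j/2}$. Call this family $\mathcal B$. The orthogonal projector $\mathcal E$ onto its span is the average of the conjugations by block-diagonal unitaries, so $\|\mathcal E\|_{4,\mathrm{cb}}\le1$.

Let $U^\dagger$ be the identity on $M_n\otimes\mathcal B^\perp$, and set
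$$\begin{aligned}
U^\dagger(\psi\otimes\beta)&=T\psi\otimes\beta+(\mathrm{id}-T^\dagger T)\psi\otimes\beta_{2L},\\
U^\dagger(\psi\otimes\beta_0)&=(\mathrm{id}-TT^\dagger)\psi\otimes\beta+T^\dagger\psi\otimes\beta_{2L},\\
U^\dagger(\psi\otimes\beta_j)&=\psi\otimes\beta_{j-1}\qquad(1\le j\le2L).
\end{aligned}$$
Since $T$ is a partial isometry, the first two lines form a unitary $2\times2$ block matrix. So $U$ is a rational gate, and (i) follows from the first line.

For (ii), take $\Psi\in M_n\otimes M_d\otimes M_b$ with $\|\Psi\|_4=1$, and write $\mathcal E\Psi=\sum_{\zeta\in\mathcal B}\psi_\zeta\otimes\zeta$. This matrix is block diagonal, so
$$\sum_{\zeta\in\mathcal B}\|\psi_\zeta\|_4^4\,\|\zeta\|_4^4\le1.$$
We now bound the $4$-norms of the parts of $U^\dagger\Psi$.

- The part $\Psi-\mathcal E\Psi$ contributes at most $2$.
- The shifts together contribute at most $\sqrt2$, since $\|\beta_{j-1}\|_4=\sqrt2\,\|\beta_j\|_4$.
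- The term $T\psi_\beta\otimes\beta$ contributes at most $\|T\|_{4,d}$.
- Each of the three remaining terms replaces a member of $\mathcal B$ by one whose $4$-norm is smaller by a factor of at least $2^{L/2}$. By Lemma 3.2 (iii), each contributes at most $n^42^{-L/2}\le1/12$.

As $2+\sqrt2+1/4<15/4$, Lemma 3.1 gives (ii). ∎

## 4. Gates from linear relations

### 4.1. Keys

Let $V\subseteq\mathbb C^N$ be a subspace spanned by rational vectors, and let $\Pi$ be its orthogonal projector, which is rational. We regard $V\otimes M_d$ as the space of $N$-tuples of matrices that satisfy all linear equations valid on $V$.

**Definition 4.1.** An *$\eta$-key* of size $d$ for $V$ is a tuple of unitaries $K_1,\dots,K_N\in M_d$ such that $\sum_u\|K_u-Z_u\|_\tau^2\le\eta^2$ for some $Z\in V\otimes M_d$. A *key* is a $0$-key.

We assume that $N\ge4$ is a power of $4$. This can be arranged by repeating a coordinate. A key extends to the padded subspace, and an $\eta$-key for the padded subspace restricts to an $\eta$-key for the original one.

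Put $n=N(N+1)/2$, so that $M_n=M_{N+1}\otimes M_{N/2}$. Define a rational map on $M_n$ by
$$T_V(\psi):=\frac1{\sqrt N}\begin{pmatrix}0&v^{\mathsf T}\\ v&0\end{pmatrix}\otimes I_{N/2},\qquad\text{where } v=\Pi\,(\psi_{11},\dots,\psi_{NN})^{\mathsf T}. \tag{3}$$
Since $\|T_V(\psi)\|_2=\|v\|$, this is a partial isometry.

**Lemma 4.2.** *Let $K$ be a key of size $d$, and set $\kappa:=(Nd)^{-1/2}\sum_{u=1}^N e_{uu}\otimes K_u$. Then $T_V^\dagger T_V\kappa=\kappa$. Furthermore, $\kappa$ and $T_V\kappa$ are flat unit vectors of rank $Nd$, so they differ by local unitaries.*

*Proof.* The first claim holds because $K\in V\otimes M_d$, and $\kappa$ is clearly flat of rank $Nd$. The block row formed by the $K_u$ has $d$ nonzero singular values, all equal to $\sqrt N$, and so does the block column. By (3), $T_V\kappa$ is flat of rank $2d\cdot N/2$. ∎

### 4.2. Recovering a key

The next result is a robust converse. Its last step uses Connes' spectral cut, as in [21, 19].

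**Theorem 4.3.** *Let $0<\eta\le1$ and $\delta:=(\eta/6N)^4$. If $V$ has no $\eta$-key of size at most $d$, then $\|T_V\|_{4,d}^4\le1-\delta$.*

*Proof.* Suppose that $\|T_V\psi\|_4^4>(1-\delta)\|\psi\|_4^4$ for some $\psi\in M_n\otimes M_d$. Let $\psi_1,\dots,\psi_N\in M_d$ be the first $N$ diagonal blocks of $\psi$. Rescale so that $\sum_u\|\psi_u\|_4^4=N$; then $\|\psi\|_4^4\ge N$. Write $\psi_u=\varphi_u+\chi_u$ with $\varphi\in V\otimes M_d$ and $\chi\in V^\perp\otimes M_d$. By (3),
$$\frac12\Big\|\frac1N\sum_u\varphi_u\varphi_u^*\Big\|_2^2+\frac12\Big\|\frac1N\sum_u\varphi_u^*\varphi_u\Big\|_2^2=\frac{\|T_V\psi\|_4^4}{N}>1-\delta. \tag{4}$$

First we show that the blocks have nearly the same moduli. Set $A=\frac1N\sum_u\psi_u\psi_u^*$. By orthogonality, $A$ is the sum of the psd matrices $\frac1N\sum_u\varphi_u\varphi_u^*$ and $\frac1N\sum_u\chi_u\chi_u^*$. Therefore
$$\Big\|\frac1N\sum_u\varphi_u\varphi_u^*\Big\|_2^2+\Big\|\frac1N\sum_u\chi_u\chi_u^*\Big\|_2^2\le\|A\|_2^2=1-\frac1N\sum_u\|\psi_u\psi_u^*-A\|_2^2. \tag{5}$$
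The same holds with all products reversed. So both squared norms in (4) are at most $1$, and hence at least $1-2\delta$.

Choose $w$ with $\|\psi_w\|_4\ge1$. After multiplying all blocks on the left by one unitary, we may assume that $\xi:=\psi_w$ is psd. Put $\alpha:=2\sqrt{N\delta}$. Then (5) and its reversed form give, for all $u$,
$$\|\psi_u\psi_u^*-\xi^2\|_2\le\alpha,\qquad\|\psi_u^*\psi_u-\xi^2\|_2\le\alpha,\qquad\Big\|\sum_v\chi_v^*\chi_v\Big\|_2\le N\alpha. \tag{6}$$

Next we pass to unitaries. Write $\psi_u=W_u|\psi_u|$ with $W_u$ unitary. From (6) and (1) we get
$$\|W_u\xi^2W_u^*-\xi^2\|_2\le2\alpha,\qquad\|W_u\xi-\psi_u\|_4^2\le\alpha. \tag{7}$$
Let $(R_u)$ be the component of $(W_u)$ in $V^\perp\otimes M_d$. The tuple $(R_u\xi^2)$ is the sum of $(\chi_u\xi)$ and the projection of $((W_u\xi-\psi_u)\xi)$ onto $V^\perp\otimes M_d$. By (6), (7) and Hölder's inequality, each of these two tuples has squared Euclidean norm at most $N\alpha\|\xi\|_4^2$. As $\|\xi\|_4\ge1$, it follows that
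$$\sum_u\|R_u\xi^2\|_2^2\le4N\alpha\,\mathrm{Tr}\,\xi^4. \tag{8}$$

Lastly, let $P_t=1_{>t}(\xi^4)$, so that $\int_0^\infty P_t\,dt=\xi^4$. We use (8), and we apply (2) and (7) to the pair $\xi^2$, $W_u\xi^2W_u^*$. This yields
$$\int_0^\infty\sum_u\Big(\|R_uP_t\|_2^2+\|W_uP_tW_u^*-P_t\|_2^2\Big)dt\le8N\alpha\int_0^\infty\mathrm{Tr}\,P_t\,dt.$$
So for some nonzero $P=P_t$ the integrand on the left is at most $8N\alpha\,\mathrm{Tr}\,P$.

On the range of $P$, let $K_u$ be a unitary polar factor of the contraction $X_u=PW_uP$. Then
$$\|K_u-X_u\|_2^2\le\mathrm{Tr}(P-X_u^*X_u)=\tfrac12\|W_uPW_u^*-P\|_2^2.$$
The tuple $Z_u=P(W_u-R_u)P$ satisfies the equations of $V$, and
$$\sum_u\|K_u-Z_u\|_2^2\le16N\alpha\,\mathrm{Tr}\,P.$$
Since $16N\alpha\le36N^2\sqrt\delta=\eta^2$, the tuple $K$ is an $\eta$-key of size $\mathrm{Tr}\,P\le d$, a contradiction. ∎

### 4.3. The gate

**Definition 4.4.** For $\ell,k\ge1$, let $U(V,\ell,k)$ be the gate that Theorem 3.3 associates with the partial isometry $T_V^{\otimes\ell}\otimes\Theta_k$.

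**Lemma 4.5.** *If $V$ has a key, then $U(V,\ell,k)$ swaps $k$ qubits catalytically.*

*Proof.* Take $\omega=(T_V\kappa)^{\otimes\ell}\otimes\beta$. By Theorem 3.3 (i), the gate maps $\omega\otimes\chi$ to $\kappa^{\otimes\ell}\otimes\beta\otimes\chi^{\mathsf T}$ for every $\chi\in M_{2^k}$. The claim now follows from Lemma 4.2. ∎

## 5. Gates that need exponentially many ancilla qubits

### 5.1. Extreme points of the elliptope

The elliptope is the set of real psd matrices with unit diagonal. The Gram matrix of unit vectors $w_u$ spanning $\mathbb R^{r+1}$ is an extreme point of this set exactly when the matrices $w_uw_u^{\mathsf T}$ span all symmetric matrices [15]. We use a rational variant of the extreme point in [18], given by the vectors
$$e_j\quad(0\le j\le r),\qquad\tfrac35e_j+\tfrac45e_l\quad(0\le j<l\le r).$$
Let $V_r$ be the complex column space of their Gram matrix. It is defined by the equations $v_{jl}=\frac35v_j+\frac45v_l$, and after padding it has $N=O(r^2)$ coordinates.

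**Lemma 5.1.** *Let $r\ge2$ be even and $\eta=1/(48r^2)$. Then $V_r$ has a key, and every $\eta$-key has size at least $2^{r/2-2}$.*

*Proof.* Take anticommuting Hermitian unitaries $\gamma_0,\dots,\gamma_r$. Together with the matrices $\frac35\gamma_j+\frac45\gamma_l$ they form a key.

Now let $K$ be an $\eta$-key and put $B=\frac35K_j+\frac45K_l$. By Cauchy–Schwarz, $\|B-K_{jl}\|_\tau\le\sqrt2\eta$. As $\|B\|_\infty\le7/5$, we get $\|B^*B-I\|_\tau\le\frac{12}5\sqrt2\eta$. On the other hand, $B^*B-I=\frac{12}{25}(K_j^*K_l+K_l^*K_j)$. Hence
$$\|K_j^*K_l+K_l^*K_j\|_\tau\le8\eta\qquad(j\ne l).$$
The unitaries $g_j=iK_0^*K_j$, for $1\le j\le r$, therefore satisfy $\|g_j-g_j^*\|_\tau\le8\eta$ and $\|g_j^*g_l+g_l^*g_j\|_\tau\le8\eta$. This gives
$$\|g_j^2-I\|_\tau\le8\eta,\qquad\|g_jg_l+g_lg_j\|_\tau\le24\eta\quad(j\ne l).$$
We conclude by Lemma A.1 with $\varepsilon=24\eta$. ∎

### 5.2. Putting everything together

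**Theorem 5.2.** *For every even $r\ge2$ there are $k=O(\log r)$, $\delta=\Omega(r^{-16})$ and a rational gate $U$ of local dimension $r^{O(1)}$ such that*
$$E_d(U)\le E(U)-\delta/2\qquad\text{for all } d<2^{r/2-2-k}.$$

*Proof.* Take $\eta$ as in Lemma 5.1 and $\delta=(\eta/6N)^4$. Let $k$ be the least integer with $2^{k/2}\ge32/\delta$, and set $U=U(V_r,1,k)$. Its local dimension is polynomial in $r$. By Lemma 4.5 and Proposition 1.4 we have $E(U)\ge2k$.

If $2^kd<2^{r/2-2}$, then Lemma 5.1, Theorem 4.3 and Lemma 3.2 give
$$\|T_{V_r}\otimes\Theta_k\|_{4,d}\le2^{k/2}(1-\delta/4).$$
Since $15/4\le2^{k/2}\delta/8$, Theorem 3.3 yields $E_d(U)\le2k+4\log(1-\delta/8)\le2k-\delta/2$. ∎

## 6. Uncomputability of gate capacities

### 6.1. Going from games to subspaces

A matrix $P$ is a projector if and only if both $I-2P$ and $I+(i-1)P$ are unitary. This lets us describe strategies by linear relations among unitaries, in the spirit of Pisier's linearization trick [17].

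Given a game $G$, introduce a coordinate $v_0$, two coordinates $v_x,v_x'$ for each question-answer pair $x=(s,a)$, and a coordinate $v_{xy}$ for each $(x,y)\in\Lambda$. Let $V_G$ be defined by the equations
$$v_x'=v_0+(i-1)\frac{v_0-v_x}2,\qquad v_{xy}=v_x+v_y-v_0,\qquad\sum_{a=1}^m\frac{v_0-v_{(s,a)}}2=v_0, \tag{9}$$
for all $x$, all $(x,y)\in\Lambda$ and all questions $s$.

**Lemma 6.1.** *There is an absolute rational constant $c\in(0,1)$ such that:*

*(i) if $G$ has a synchronous strategy of loss $0$, then $V_G$ has a key;*

*(ii) if $V_G$ has a $cm^{-8}$-key, then $G$ has a synchronous strategy of loss less than $1/2$.*

*Proof.* In (i) we have $P_xP_y=0$ on $\Lambda$. A key is given by $K_0=I$, $K_x=I-2P_x$, $K_x'=I+(i-1)P_x$ and $K_{xy}=I-2P_x-2P_y$.

For (ii), let $K$ be an $\eta$-key with $\eta\le1/m$. All implied constants below are absolute. Multiplying on the left by $K_0^*$, we may assume that $K_0=I$. In the norm $\|\cdot\|_\tau$, the tuple $K$ satisfies the first two equations of (9) up to $O(\eta)$, and the third up to $O(m\eta)$.

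We begin by extracting projectors. The matrix $B=I+(i-1)(I-K_x)/2$ is within $O(\eta)$ of a unitary, and direct expansion gives $B^*B-I=(K_x-K_x^*)/2i$. So the imaginary part of $K_x$ has norm $O(\eta)$. Let $P_x$ be the spectral projector of $K_x$ for the open left half-plane. A point $z$ of the unit circle is within $\sqrt2\,|\mathrm{Im}\,z|$ of the nearer of $\pm1$. Hence
$$\|K_x-(I-2P_x)\|_\tau=O(\eta).$$
For $(x,y)\in\Lambda$, the Hermitian matrix $M=I-2P_x-2P_y$ is then within $O(\eta)$ of $K_{xy}$. Thus
$$8\|P_xP_y\|_\tau^2=\tau(M^2-I)=O(\eta). \tag{10}$$

Next we correct these projectors to measurements. Fix $s$, write $P_a=P_{(s,a)}$, and set $R=\sum_aP_a$. We have $\|R-I\|_\tau=O(m\eta)$, and so
$$\sum_{a\ne b}\|P_aP_b\|_\tau^2=\tau(R^2-R)=O(m\eta).$$
For $L=\sum_aaP_a$ we have $(L-aI)P_a=\sum_{b\ne a}bP_bP_a$, which has norm $O(m^2\sqrt\eta)$. Round each eigenvalue of $L$ to a nearest element of $[m]$, and let $\tilde P_a$ be the resulting spectral projectors. They sum to $I$, and
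$$\|(I-\tilde P_a)P_a\|_\tau\le2\|(L-aI)P_a\|_\tau=O(m^2\sqrt\eta).$$
The same bound holds for $\|\tilde P_aP_b\|_\tau$ when $b\ne a$. From the identity
$$\tilde P_a-P_a=\tilde P_a(I-R)+\sum_{b\ne a}\tilde P_aP_b-(I-\tilde P_a)P_a$$
we obtain $\|\tilde P_a-P_a\|_\tau=O(m^3\sqrt\eta)$.

By (10), the strategy $\tilde P$ satisfies $\tau(\tilde P_x\tilde P_y)=\|\tilde P_x\tilde P_y\|_\tau^2=O(m^6\eta)$ on $\Lambda$. Its loss is therefore $O(m^8\eta)$. This is below $1/2$ for $\eta=cm^{-8}$ with $c$ small enough. ∎

### 6.2. The reduction

We can now prove Result 2.

**Theorem 6.2.** *From a Turing machine $\mathcal M$ and $k\ge1$ one can compute a rational gate $U$ that swaps $k$ qubits catalytically if $\mathcal M$ halts, and satisfies $E(U)\le8$ otherwise.*

*Proof.* Let $G$ be the game of Theorem 2.1, and let $V\subseteq\mathbb C^N$ be $V_G$ after padding. Set $\eta=cm^{-8}$ and $\delta=(\eta/6N)^4$. Compute $\ell$ with $(1-\delta)^{\ell/4}\,2^{k/2}\le1/4$, and output $U=U(V,\ell,k)$.

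If $\mathcal M$ halts, then $V$ has a key by Lemma 6.1 (i), and Lemma 4.5 applies.

If $\mathcal M$ does not halt, then $V$ has no $\eta$-key of any size, by Lemma 6.1 (ii). Theorem 4.3 gives
$$\|T_V\|_{4,\mathrm{cb}}^4\le1-\delta. \tag{11}$$
By Lemma 3.2 (ii) and (iv), $\|T_V^{\otimes\ell}\otimes\Theta_k\|_{4,\mathrm{cb}}\le1/4$. Theorem 3.3 then shows that $E(U)\le4\log4=8$. ∎

**Corollary 6.3.** *(i) Fix $a\ge1$ and let $F$ be one of $E,C,Q$. No algorithm returns, for every rational gate $U$, a number between $F(U)/a-a$ and $aF(U)+a$.*

*(ii) For every computable $f:\mathbb N\to\mathbb N$ and every $k\ge1$, there is a rational gate $U$, of some local dimension $n$, with $E(U)\ge2k$ and $E_{f(n)}(U)<9$.*

*Proof.* Consider the gates of Theorem 6.2. By Proposition 1.4, they have $F(U)\ge k$ in the halting case and $F(U)\le8$ otherwise. For $k>10a^2$, an algorithm as in (i) would separate the two cases and decide the halting problem.

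If (ii) failed, the halting case would always give $E_{f(n)}(U)\ge9$. Computing $E_{f(n)}(U)$ within $1/3$ would again decide the halting problem. ∎

## 7. Hamiltonians

For a self-adjoint linear map $H$ on a bipartite space, the entangling capacity [7, 2] is
$$\Gamma(H):=\sup_{\psi}\ \frac{d}{dt}S(e^{-iHt}\psi)\Big|_{t=0},$$
where $\psi$ ranges over unit vectors with finite ancillas. Since $\Gamma(aH)=a\Gamma(H)$ for $a>0$, any computable gap can be scaled up. So Result 3 follows from the next theorem.

**Theorem 7.1.** *From a Turing machine $\mathcal M$ one can compute a rational Hamiltonian $H$, an integer $q$ and a rational $\delta>0$ such that $\Gamma(H)\ge4q-\delta/2$ if $\mathcal M$ halts, and $\Gamma(H)\le4q-\delta$ otherwise.*

*Proof.* Take $V$ and $\delta$ from the proof of Theorem 6.2, with $T_V$ acting on $M_n$. Choose integers $q$ and $\ell$ such that
$$\lambda:=q\ln4-\delta\ge128n^4/\delta,\qquad\ell\ge8q/\delta.$$
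On $M_{4^q}$ define $B(\psi)=2^{-q}\psi_{11}I$, and put $J_0=T_V^\dagger\otimes B$. On $(M_n\otimes M_{4^q})^{\otimes\ell}\otimes M_{\ell+1}$, with the last factor indexed from $0$, define
$$J(\psi\otimes e_{j-1,j-1})=J_0^{(j)}\psi\otimes e_{jj}\qquad(1\le j\le\ell).$$
Here $J_0^{(j)}$ acts on the $j$th factor, and $J$ vanishes on the other matrix units of $M_{\ell+1}$. Set $H=i(J-J^\dagger)$.

For $1/p=1/2+x$ we have $\|B\|_{p,\mathrm{cb}}=4^{qx}$. As $J$ reads and writes only diagonal blocks, Lemma 3.2 gives
$$\|J\|_{p,\mathrm{cb}}\le4^{qx}\,\|T_V\|_{p',\mathrm{cb}}. \tag{12}$$

Let $\psi=\sum_js_jx_jy_j^*$ be a singular value decomposition of a unit vector, with all $s_j>0$. Define
$$\psi(z)=\sum_js_j^{1+2z}x_jy_j^*,\qquad F(z)=\langle\psi(-\bar z),J\psi(z)\rangle.$$
The function $F$ is entire. Since $-iH=J-J^\dagger$, differentiating the entropy gives
$$\ln2\cdot\frac d{dt}S(e^{-iHt}\psi)\Big|_{t=0}=-2\,\mathrm{Re}\langle\psi'(0),(J-J^\dagger)\psi\rangle=2\,\mathrm{Re}\,F'(0). \tag{13}$$

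Suppose that $\mathcal M$ halts, and take $\kappa$ from Lemma 4.2. Consider
$$\psi=\frac1{\sqrt{\ell+1}}\sum_{j=0}^\ell(\kappa\otimes2^{-q}I)^{\otimes j}\otimes(T_V\kappa\otimes e_{11})^{\otimes(\ell-j)}\otimes e_{jj}.$$
Each summand is flat. For $j<\ell$, the map $J$ sends summand $j$ to summand $j+1$, whose rank is $4^q$ times larger. Hence $F(z)=\frac\ell{\ell+1}4^{qz}$, and (13) gives $\Gamma(H)\ge4q\ell/(\ell+1)\ge4q-\delta/2$.

Suppose that $\mathcal M$ does not halt, and let $\psi$ be arbitrary. For $x=\mathrm{Re}\,z\in[-1/4,1/4]$ we have $\|\psi(z)\|_p=\|\psi(-\bar z)\|_{p'}=1$, so $|F(z)|$ is bounded by (12). For $0\le x\le1/4$, interpolation and (11) give $\|T_V\|_{p',\mathrm{cb}}\le e^{-\delta x}$. Using also Lemma 3.2 (iii), we see that $g(z)=e^{-\lambda z}F(z)$ satisfies
$$|g(x)|\le1\quad(0\le x\le\tfrac14),\qquad|g(z)|\le2n^4\quad(|z|\le\tfrac14).$$
Cauchy's estimates now give $|g(x)-g(0)-xg'(0)|\le64n^4x^2$ for $0\le x\le1/8$. Taking $x=1/\lambda$, we obtain
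$$\mathrm{Re}\,F'(0)=\lambda\,\mathrm{Re}\big(g(0)+g'(0)/\lambda\big)\le\lambda+64n^4/\lambda\le q\ln4-\delta/2.$$
By (13), $\Gamma(H)\le4q-\delta$. ∎

## Appendix A. Approximate representations of Clifford algebras

Bounds of the following kind are known [20, 19]. We include a short proof, which follows the Fourier argument of Gowers and Hatami [9].

**Lemma A.1.** *Let $r\ge2$ be even and $r^2\varepsilon\le1/2$. Suppose that unitaries $g_1,\dots,g_r\in M_d$ satisfy $\|g_j^2-I\|_\tau\le\varepsilon$ and $\|g_jg_l+g_lg_j\|_\tau\le\varepsilon$ for $j\ne l$. Then $d\ge2^{r/2-2}$.*

*Proof.* Let $\gamma_1,\dots,\gamma_r$ be anticommuting Hermitian unitaries of size $h=2^{r/2}$. For $A\subseteq[r]$, let $\gamma_A$ and $g_A$ be the products over $A$ in increasing order. The $h^2$ matrices $\gamma_A$ are pairwise orthogonal, and $\gamma_A\gamma_B=\sigma_{AB}\gamma_{A\triangle B}$ for certain signs $\sigma_{AB}$. Deriving this identity takes at most $r^2$ uses of the defining relations. Hence
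$$\|g_Ag_B-\sigma_{AB}\,g_{A\triangle B}\|_\tau\le r^2\varepsilon\le1/2.$$
Set $F=h^{-2}\sum_Ag_A\otimes\gamma_A$. Then $\|F\|_2^2=d/h$, and
$$\mathrm{Re}\,\mathrm{Tr}(F^2F^*)=\frac{d}{h^5}\sum_{A,B}\mathrm{Re}\,\tau\big(\sigma_{AB}\,g_Ag_Bg_{A\triangle B}^*\big)\ge\frac d{2h}.$$
The left side is at most $\|F\|_2^3=(d/h)^{3/2}$. Therefore $d\ge h/4$. ∎
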